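\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\aaa}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\heading}[1]{\medskip\noindent\textbf{#1}}

\title{Smoothed Slices of Convex Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n$ points in the unit ball of $\R^d$ be perturbed by Gaussian noise with standard deviation $\sigma$, and intersect their convex hull with a fixed $k$-plane through the origin. We prove that the expected number of facets of this slice is at most $[C d^{3/2}\sqrt{\log n}\,(\sigma^{-1}+\sqrt{\log n}+\sqrt{k})]^{k-1}$, and that the exponent $k-1$ of $\sigma^{-1}$ is best possible if $d \geq 2k$. For $k=2$, the quantity is the shadow size in the smoothed analysis of the simplex method. Its noise exponent, known to lie between $1/2$ and $3/2$, is therefore equal to $1$. The upper bound also lowers the dependence on the dimension from $d^2$ to $d^{3/2}$.
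\end{abstract}

\noindent\textbf{Mathematics Subject Classification:} 60D05, 52B12, 90C05.

\section{Introduction}
\label{sec:1}

Given points $\bar a_1,\ldots,\bar a_n$ of norm at most $1$ in $\R^d$, a \emph{Gaussian perturbation} replaces them by $a_i=\bar a_i+g_i$, in which the $g_i$ are independent centered Gaussian vectors with covariance $\sigma^2$ times the identity. We write $Q=\conv\{a_1,\ldots,a_n\}$ and call $Q\cap W$ the \emph{slice} of $Q$ by a linear subspace $W$ of dimension $k$. The subspace and the means $\bar a_i$ are arbitrary, but they are chosen before the noise. Throughout, $2\leq k\leq d<n$, and logarithms are natural.

Interest in slices comes from linear programming. By polarity, they describe the \emph{shadow} of the feasible region $\{v \mid \ip{a_i}{v}\leq 1 \text{ for all } i\}$, which is its orthogonal projection to $W$. For $k=2$, the shadow vertex rule of the simplex method walks along the boundary of this polygon. Spielman and Teng \cite{ST04} proved that its expected size is polynomial in $n$, $d$ and $1/\sigma$, and this \emph{shadow bound} is the geometric core of their smoothed analysis. The true order of its dependence on $\sigma$ has remained open, and it is the subject of this paper.

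With probability $1$, the perturbed points are \emph{generic}, by which we mean:
\begin{enumerate}
\item any $d+1$ of them are affinely independent, and any $d$ are linearly independent;
\item no hyperplane spanned by $d$ of them contains a translate of $W$;
\item $W$ avoids the affine hull of any $d-k$ or fewer of them.
\end{enumerate}
Then $Q$ is simplicial. If a facet of $Q$ meets $W$, then property~3 puts the origin in the interior of its projection to $W^\perp$. So $W$ passes through the relative interior of the facet, and it does so transversally by property~2. The facets of the slice thus correspond one-to-one to the facets of $Q$ that meet $W$. We write $N$ for their number.

\begin{theorem}[Main Result]
\label{thm:main}
There is an absolute constant $C$ such that all choices of the means, of $W$, and of $\sigma>0$ satisfy
\begin{align}
\E[N] &\leq \left[ C d^{3/2}\sqrt{\log n}\left(\frac1\sigma+\sqrt{\log n}+\sqrt{k}\right)\right]^{k-1}.
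\label{eq:upper}
\end{align}
Conversely, for $d\geq 2k$ there is $c_d>0$ such that, whenever $n\geq\sigma^{-(d-k-1)/2}$ and $\sigma\sqrt{\log n}\leq c_d$, some choice of the means satisfies
\begin{align}
\E[N] &\geq c_d\left(\frac{1}{\sigma\sqrt{\log n}}\right)^{k-1}.
\label{eq:lower}
\end{align}
\end{theorem}

For fixed $d\geq 2k$ and $n$ a sufficiently large power of $1/\sigma$, the two bounds agree up to a power of $\log(1/\sigma)$. Table~\ref{tbl:bounds} compares the case $k=2$ with earlier work. The best previous bounds known to us have noise exponent $3/2$ from above and $1/2$ from below. The former is due to Huiberts, Lee and Zhang \cite{HLZ23}, who also give a lower bound of the latter order; for $d=2$ see Devillers, Glisse, Goaoc and Thomasse \cite{DGGT16}. Bach and Huiberts \cite{BH25} obtain a simplex algorithm with $O(d^{11/4}\sigma^{-1/2}\log^{7/4}n)$ pivot steps by choosing the plane partly at random, and they show that this dependence on $\sigma$ is optimal up to logarithms. By \eqref{eq:lower}, their exponent is out of reach for fixed planes, already in $\R^4$. For constant $\sigma$, our upper bound is within a factor $O(\sqrt{\log n})$ of the order $d^{3/2}\sqrt{\log n}$ that Borgwardt \cite{Bor87} found for centered Gaussians as $n\to\infty$. For $k\geq3$, we know of no earlier bound that is polynomial in $d$, $\log n$ and $1/\sigma$.

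\begin{table}[hbt]
\centering
\begin{tabular}{l|l}
Spielman and Teng \cite{ST04} & $O(n d^3\sigma^{-6})$\\
Deshpande and Spielman \cite{DS05} & $O(d n^2\sigma^{-2}\log n)$\\
Vershynin \cite{Ver09} & $O(d^3\sigma^{-4})$\\
Dadush and Huiberts \cite{DH20} & $O(d^2\sigma^{-2}\sqrt{\log n})$\\
Huiberts, Lee and Zhang \cite{HLZ23} & $O(d^{13/4}\sigma^{-3/2}\log^{7/4}n)$\\ \hline
Theorem \ref{thm:main} & $O(d^{3/2}\sigma^{-1}\sqrt{\log n})$
\end{tabular}
\caption{Upper bounds on the expected size of a slice by a fixed $2$-plane. Only the term that dominates for small $\sigma$ is shown.}
\label{tbl:bounds}
\end{table}

We write our count in coordinates modeled on those that Edelsbrunner and Nikitenko \cite{EN17} developed for $k$-dimensional slices of Poisson--Voronoi tessellations. They trade the points that generate a face of the slice for an \emph{anchor} in the slicing plane, a radius, and a shape, so that the emptiness of the circumscribed sphere and the type of the face depend on separate variables. We get a similar separation with hyperplanes in place of spheres. Stationarity lets them evaluate the resulting integral. Since our means are unknown, we instead compare the integral with a displaced copy of itself.

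Several other ingredients have precedents. Conditioning on the shape of a facet and moving it against the noise is used in \cite{ST04,DH20,HLZ23}. Playing edge lengths against exterior angles is the idea of \cite{HLZ23}, and our clearance and depth correspond to the slacks and multipliers of \cite{BH25}. The packing on a large sphere goes back to \cite{Dud74,BI75}. Our example is polar to a deformed product in the spirit of Amenta and Ziegler \cite{AZ99}, arranged to survive the noise.

\heading{Outline.}
Section~\ref{sec:2} introduces two measures of robustness for a facet and explains the exponent for $k=2$. Section~\ref{sec:3} translates from slices to shadows. Section~\ref{sec:4} derives the anchored integral formula, and Section~\ref{sec:5} applies it to prove \eqref{eq:upper}. Section~\ref{sec:6} proves \eqref{eq:lower}. Section~\ref{sec:7} lists open questions. Appendix~\ref{app:A} collects the Gaussian estimates.

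\section{Two Dimensions}
\label{sec:2}

For $k=2$, the slice is a convex polygon, and the deterministic part of the argument is especially short. The definitions and the lemma in this section apply to every $k$.

\heading{Clearance and depth.}
Let $F=\conv\{a_i\mid i\in I\}$ be a facet of $Q$ that meets $W$. We scale its outer normal $\nu$ so that the orthogonal projection $\theta$ of $\nu$ to $W$ is a unit vector. Then $\theta$ is the outer unit normal of the facet $F\cap W$ of the slice. We attach three numbers to $F$:
\begin{description}
\item[height:] the constant value $t$ of $\ip{\nu}{\cdot}$ on $F$;
\item[clearance:] the minimum of $t-\ip{\nu}{a_j}$ over all $j\notin I$;
\item[depth:] the largest $\eps$ such that some point of $F\cap W$ has all $d$ barycentric coordinates at least $\eps$.
\end{description}
A point of $F\cap W$ that realizes the depth is called a \emph{deep point} of $F$.

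\begin{lemma}[Gap]
\label{lem:gap}
Let $F\neq F'$ be facets of $Q$ that meet $W$, with deep points $y$ and $y'$. If $F$ has clearance at least $s$ and $F'$ has depth at least $\eps$, then $\ip{\theta}{y-y'}\geq\eps s$.
\end{lemma}
\begin{proof}
Write $y'=\sum\lambda_ja_j$ as a convex combination of the vertices of $F'$. Since $y,y'\in W$, we have $\ip{\theta}{y-y'}=\ip{\nu}{y-y'}=\sum\lambda_j(t-\ip{\nu}{a_j})$. All terms are non-negative. Some vertex of $F'$ is not a vertex of $F$, and its term is at least $\eps s$.
\end{proof}

\heading{Counting edges.}
Suppose $k=2$, the slice lies in a disk of radius $R$, and $m\geq2$ of its edges have clearance at least $s$ and depth at least $\eps$. List their deep points $y_i$ and normals $\theta_i$ in cyclic order. Two applications of Lemma~\ref{lem:gap} give $2\eps s\leq\norm{\theta_i-\theta_{i+1}}\cdot\norm{y_i-y_{i+1}}$. The first factors add up to at most $2\pi$ and the second to at most $2\pi R$, so the Cauchy--Schwarz inequality implies
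\begin{align}
m\sqrt{2\eps s}&\leq 2\pi\sqrt R .
\label{eq:planar}
\end{align}
We will show that, for small $\sigma$ and up to factors in $d$ and $\log n$, a constant fraction of the edges has clearance and depth both of order at least $\sigma$. Then \eqref{eq:planar} gives $m$ of order at most $1/\sigma$.

\heading{An example.}
Here is an informal reason why both factors $\sigma$ are needed. Place two regular polygons with edge length $\delta$ in orthogonal planes of $\R^4$. Every pair of edges, one from each polygon, spans a facet of the convex hull, and this structure tolerates displacements of order $\delta^2$. Let $W$ be the plane of the first polygon, and push its vertices out of $W$ by a small multiple of $\delta^2$, alternating between two orthogonal directions. Along each edge of the first polygon, $W$ now crosses the facets that belong to a quarter of the second polygon. The slice has order $\delta^{-2}$ edges, and it keeps them under noise of order $\delta^2$. Section~\ref{sec:6} makes this precise.

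\section{Connection to Linear Programming}
\label{sec:3}

Let $P=\{v\in\R^d\mid\ip{a_i}{v}\leq1\text{ for all }i\}$. A vertex $v$ of $P$ corresponds to the facet $F$ of $Q$ in the hyperplane $\ip{\cdot}{v}=1$. The facets so obtained are those that have the origin on their inner side, and the normal cone of $P$ at $v$ is the cone over $F$.

Every vertex of the shadow is the image of a vertex $v$ of $P$ that maximizes a non-zero objective in $W$. This objective lies in the cone over $F$, so $F$ meets $W$. Conversely, if $F$ meets $W$, then $W$ meets the interior of the cone, and $v$ is the unique maximizer for an open set of objectives in $W$. Hence, the vertices of the shadow correspond one-to-one to the facets of $Q$ that meet $W$ and have the origin on their inner side. All facets found in Section~\ref{sec:6} are of this kind, so Theorem~\ref{thm:main} carries over.

\begin{corollary}[Shadow Size]
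\label{cor:shadow}
Both bounds of Theorem~\ref{thm:main} hold for the expected number of vertices of the projection of $P$ to $W$. In particular, the expected number of vertices of the shadow on a fixed $2$-plane is
\begin{align}
O\!\left(d^{3/2}\sigma^{-1}\sqrt{\log n}+d^{3/2}\log n\right),
\label{eq:shadow}
\end{align}
and for $d=4$ and $n=\lceil\sigma^{-1/2}\rceil$ it can be $\Omega\big(\sigma^{-1}/\sqrt{\log(1/\sigma)}\big)$ as $\sigma\to0$.
\end{corollary}

Thus \eqref{eq:shadow} bounds the expected number of pivot steps that the shadow vertex rule takes on $P$ between the optimal vertices of two objectives fixed in advance. For general $k$, the corollary bounds the number of vertices that are optimal for some member of a $k$-dimensional linear family of objectives.

\section{Anchored Integral Formula}
\label{sec:4}

We need coordinates for $d$ points in which the clearance and the depth can be changed independently. The resulting formula is a counterpart for hyperplanes of the anchored Blaschke--Petkantschin formula in \cite{EN17}. It is easier to prove because, for fixed shape, the change of variables is linear.

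\heading{Anchored coordinates.}
Let $\aaa=(a_1,\ldots,a_d)$ be a sequence of points with centroid $c$. Its \emph{shape} is $\uu=(a_1-c,\ldots,a_d-c)$, which belongs to the linear space $U$ of sequences with sum zero. For almost every $\uu$, the span $H$ of $\uu$ is a hyperplane that does not contain $W$. We set
\begin{align*}
L&=H\cap W, & M&=H\cap L^\perp ,
\end{align*}
which have dimensions $k-1$ and $d-k$, and we write $K$ for the orthogonal projection of $\conv\uu$ to $M$. If $k=d$, then $M=K=\{0\}$ carries the unit point mass. There are two unit vectors $\theta\in W$ orthogonal to $L$. Each determines a normal $\nu$ of $H$ with $\ip{\nu}{\theta}=1$, and the projection of $\nu$ to $W$ is $\theta$.

Since $\R^d$ is the direct sum of $W$ and $M$, we can write $c=p-x$ with unique $p\in W$ and $x\in M$. We call $p$ the \emph{anchor} and $x$ the \emph{offset} of $\aaa$. The hyperplane $c+H$ through the points meets $W$ in $p+L$, and $p$ is the point of this flat closest to $c$. The function $\ip{\nu}{\cdot}$ has the value $t=\ip{\theta}{p}$ on the hyperplane. In particular, $t\theta\in p+L$, which implies
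\begin{align}
\norm{x}&\leq\norm{c-t\theta}\leq\norm{c}+|t| .
\label{eq:offset}
\end{align}

\begin{lemma}[Anchored Change of Variables]
\label{lem:change}
For every non-negative measurable $f\colon(\R^d)^d\to\R$,
\begin{align}
\int_{(\R^d)^d} f(\aaa)\dd\aaa
&= d^{d/2}\int_{\uu\in U}\int_{p\in W}\int_{x\in M} f(p-x+\uu)\,\norm{\nu}^{-1}\dd x\dd p\dd\uu .
\end{align}
\end{lemma}
\begin{proof}
The map $\aaa\mapsto(\sqrt d\,c,\uu)$ is an isometry, so $\mathrm{d}\aaa=d^{d/2}\dd c\dd\uu$. Fix $\uu$. Orthonormal bases of $L$ and $M$ together form an orthonormal basis of $H$, and $\theta$ completes the basis of $L$ to one of $W$. The Jacobian of $(p,x)\mapsto p-x$ is therefore the distance of $\theta$ from $H$, which is $1/\norm{\nu}$.
\end{proof}

\heading{Probability of a facet.}
Fix a set $I$ of $d$ indices, let $\bar c$ be the centroid of their means, and define
\begin{align*}
\psi(c)&=\exp\left(-\tfrac{d}{2\sigma^2}\norm{c-\bar c}^2\right), &
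\PP_\emptyset(\nu,t)&=\PP[\ip{\nu}{a_j}\leq t\text{ for all }j\notin I].
\end{align*}
For $s\geq0$ and a measurable function $\eps\colon\R\to[0,1/d)$, we write $\Pi_I(s,\eps)$ for the probability that the points with indices in $I$ span a facet of $Q$ that meets $W$, has clearance at least $s$, and has depth at least $\eps(t)$, in which $t$ is its height.

\begin{theorem}[Anchored Facet Formula]
\label{thm:formula}
There is a measure $\mathfrak m$ on the pairs $(\uu,\theta)$, not depending on $s$ and $\eps$, such that
\begin{align}
\Pi_I(s,\eps)&=\int_{(\uu,\theta)}\int_{p\in W}\PP_\emptyset(\nu,t-s)
\int_{x\in(1-d\eps(t))K}\psi(p-x)\dd x\dd p\dd\mathfrak m ,
\label{eq:formula}
\end{align}
in which $t=\ip{\theta}{p}$.
\end{theorem}
\begin{proof}
Let $\bar\uu$ be the shape of the means. Since
$\sum_{i\in I}\norm{a_i-\bar a_i}^2=d\norm{c-\bar c}^2+\norm{\uu-\bar\uu}^2$,
the joint density of the $d$ points is $\psi(c)$ times a function of $\uu$. We apply Lemma~\ref{lem:change}, sum over the two choices of $\theta$, and collect all factors that depend only on $\uu$ in $\mathfrak m$. Because $n>d$, at most one of the two choices gives an outer normal of $Q$.

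Given the $d$ points, they span a facet with outer normal $\nu$ and clearance at least $s$ with probability $\PP_\emptyset(\nu,t-s)$. The points of the simplex whose barycentric coordinates are all at least $\eps(t)$ form the set $c+(1-d\eps(t))\conv\uu$. It meets $W$ iff it meets $p+L=c+x+L$. As $H$ is the orthogonal sum of $L$ and $M$, this happens iff $x\in(1-d\eps(t))K$.
\end{proof}

\section{Expected Number of Facets}
\label{sec:5}

We now prove \eqref{eq:upper}. Set
\begin{align}
\gamma&=\sigma\sqrt{\log n}, &
s&=\frac{\sigma}{d\sqrt{\log n}}, &
\eps(t)&=\frac{s}{d\,(1+4\gamma+|t|)} .
\label{eq:parameters}
\end{align}
Since $n\geq3$, we have $\log n\geq1$, and therefore $s\leq\gamma$ and $d\eps(t)\leq s/(4\gamma)\leq1/(4d)$. We call a facet of $Q$ \emph{robust} if it meets $W$, its clearance is at least $s$, and its depth is at least $\eps(t)$. Let $N^*$ be the number of robust facets.

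\heading{Moving the anchor.}
The first step compares the integral for all facets with the integral for the robust ones.

\begin{lemma}[Robust Fraction]
\label{lem:fraction}
$\E[N]\leq1+\frac43e^7\,\E[N^*]$.
\end{lemma}
\begin{proof}
Fix $I$. In \eqref{eq:formula}, we replace $p$ by $p+s\theta$, which turns $t$ into $t+s$. Abbreviating $\omega=d\eps(t+s)$, we then replace $x$ by $(1-\omega)x$ in the inner integral. This gives
\begin{align}
\Pi_I(s,\eps)&=\int_{(\uu,\theta)}\int_{p\in W}\PP_\emptyset(\nu,t)
\int_{x\in K}(1-\omega)^{d-k}\,\psi(c+\Delta)\dd x\dd p\dd\mathfrak m ,
\label{eq:moved}
\end{align}
with $c=p-x$ and $\Delta=s\theta+\omega x$. The integral for $\Pi_I(0,0)$ is the same, except that it has $\psi(c)$ in place of $(1-\omega)^{d-k}\psi(c+\Delta)$.

We have $(1-\omega)^{d-k}\geq1-d\omega\geq\frac34$. Suppose $\norm{c-\bar c}\leq3\gamma$. Then \eqref{eq:offset} and $\norm{\bar c}\leq1$ imply
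\[
\norm{x}\leq1+3\gamma+|t|\leq1+4\gamma+|t+s| .
\]
Hence $\omega\norm{x}\leq s$ and $\norm{\Delta}\leq2s$. Using $d\gamma s=\sigma^2$, we get
\begin{align}
\log\frac{\psi(c)}{\psi(c+\Delta)}
&=\frac{d}{\sigma^2}\left(\ip{c-\bar c}{\Delta}+\tfrac12\norm{\Delta}^2\right)
\leq\frac{d\,(6\gamma s+2s^2)}{\sigma^2}
=6+\frac{2}{d\log n}\leq7 .
\end{align}
The part of the integral for $\Pi_I(0,0)$ with $\norm{c-\bar c}\leq3\gamma$ is thus at most $\frac43e^7\,\Pi_I(s,\eps)$. The remaining part is at most the probability that $\norm{c-\bar c}>3\gamma$. The vector $c-\bar c$ is Gaussian with variance $\sigma^2/d$ in each coordinate, so \eqref{eq:tail} in Appendix~\ref{app:A} bounds this probability by $2^{d/2}n^{-9d/4}\leq n^{-d}$. It remains to add over the at most $n^d$ choices of $I$.
\end{proof}

\heading{Packing.}
The second step extends \eqref{eq:planar} to $k$ dimensions.

\begin{lemma}[Packing]
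\label{lem:packing}
Suppose the slice lies in the ball of radius $R$ about the origin, and let $s_0,\eps_0>0$ satisfy $\eps_0s_0\leq R$. Then at most $2k\,[9R/(\eps_0s_0)]^{(k-1)/2}$ facets have clearance at least $s_0$ and depth at least $\eps_0$.
\end{lemma}
\begin{proof}
For each such facet, follow the ray from its deep point $y$ in direction $\theta$ until it reaches the sphere of radius $2R$ in $W$, say at $q=y+\ell\theta$. Note that $\ell\geq R$. For two facets, the inequality $\norm{v+w}^2\geq4\ip{v}{w}$ and Lemma~\ref{lem:gap} give
\[
\norm{q-q'}^2\geq4\ip{y-y'}{\ell\theta-\ell'\theta'}
=4\ell\ip{\theta}{y-y'}+4\ell'\ip{\theta'}{y'-y}\geq8R\eps_0s_0 .
\]
The $k$-dimensional balls with radius $r=\sqrt{R\eps_0s_0}\leq R$ about the points $q$ are therefore disjoint. They lie between the spheres with radii $2R-r$ and $2R+r$, so their number is at most $[(2R+r)^k-(2R-r)^k]/r^k\leq2k(3R/r)^{k-1}$.
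\end{proof}

\heading{The upper bound.}
Let $R_0$ be the largest norm of the projections of the $a_i$ to $W$, and set $R=1+4\gamma+R_0$. The slice lies in the ball of radius $R_0$, so each of its facets has $|t|\leq R_0$. Every robust facet thus has depth at least $s/(dR)$. Lemma~\ref{lem:packing} applies with $s_0=s$ and $\eps_0=s/(dR)$, and it yields
\begin{align}
N^*&\leq2k\left(\frac{3\sqrt d\,R}{s}\right)^{k-1}
=2k\left(3d^{3/2}\sqrt{\log n}\cdot\frac R\sigma\right)^{k-1}.
\end{align}
By Lemma~\ref{lem:maximum}, we have $\E[R^{k-1}]^{1/(k-1)}\leq2+6\gamma+4\sigma\sqrt k$. Together with Lemma~\ref{lem:fraction}, this gives
\begin{align}
\E[N]&\leq1+\tfrac83e^7k\left[3d^{3/2}\sqrt{\log n}\left(\tfrac2\sigma+6\sqrt{\log n}+4\sqrt k\right)\right]^{k-1},
\end{align}
which implies \eqref{eq:upper} because $k\leq2^{k-1}$.

\section{Construction}
\label{sec:6}

We turn to \eqref{eq:lower}. Assume $d\geq2k$, put $V=W^\perp$, and write points as pairs $(y,z)\in W\times V$. Let $\kappa>0$ be sufficiently small in terms of $d$, let $0<\delta\leq\kappa$, and set
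\begin{align*}
\tau&=\kappa\delta^2, & \eta&=\kappa^2\delta^2 .
\end{align*}
In this section, the constants in $O(\cdot)$ and $\Omega(\cdot)$ depend on $d$ but not on $\kappa$ or $\delta$.

\heading{Clusters and net.}
Since $\dim V\geq k$, we can pick orthonormal vectors $b_1,\ldots,b_k\in V$. The configuration has two kinds of points.
\begin{itemize}
\item For each $w$ in a maximal $4\delta$-separated subset of the unit sphere of $W$, there is a \emph{cluster} of $k$ points $(w+\delta f_i,-\tau b_i)$. Here $f_1,\ldots,f_k$ are the vertices of a regular simplex inscribed in the unit sphere of $W\cap w^\perp$.
\item For each $q$ in a maximal $\delta$-separated subset of the unit sphere of $V$, there is a \emph{net point} $(0,q)$. Net points may be repeated any number of times.
\end{itemize}
There are $\Omega(\delta^{-(k-1)})$ clusters. Without repetitions, the total number of points is $O(\delta^{-(d-k-1)})$, and all have norm at most $2$.

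\begin{lemma}[Stable Facets]
\label{lem:stable}
Move each point by at most $\eta$ to a generic configuration. Then $\Omega(\delta^{-2(k-1)})$ facets of the convex hull meet $W$ and have the origin on their inner side.
\end{lemma}
\begin{proof}
Fix a cluster, with direction $w$, and let $a_i=(y_i,z_i)$, for $1\leq i\leq k$, be its points after the move. Note that $\norm{z_i}\leq2\tau$. We will find $\Omega(\delta^{-(k-1)})$ facets that contain these $k$ points and no point of another cluster.

\emph{Step 1: eliminating the cluster.}
Let $y=\sum\alpha_iy_i$, and write $y^\perp$ for its component orthogonal to $w$. Then
\[
\ip{y}{w}=\sum\alpha_i+O(\eta\norm{\alpha}),\qquad
y^\perp=\delta\sum\alpha_if_i+O(\eta\norm{\alpha}).
\]
The linear map $\alpha\mapsto(\sum\alpha_i,\sum\alpha_if_i)$ has an inverse of norm $O(1)$, and $\eta/\delta\leq\kappa$. It follows that
\begin{align}
\norm{\alpha}&=O\big(|\ip{y}{w}|+\norm{y^\perp}/\delta\big).
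\label{eq:alpha}
\end{align}
In particular, $y_1,\ldots,y_k$ is a basis of $W$. Every point $a=(y,z)$ can therefore be written as
\begin{align}
a&=\sum\alpha_ia_i+(0,\tilde z), &&\text{with}\quad \tilde z=z-\sum\alpha_iz_i ,
\label{eq:eliminate}
\end{align}
and we set $\beta=1-\sum\alpha_i$. For each $\zeta\in V$, there is a unique $v\in\R^d$ with $V$-component $\zeta$ and $\ip{a_i}{v}=1$ for $1\leq i\leq k$. By \eqref{eq:eliminate}, we have $\ip{a}{v}-1=\ip{\tilde z}{\zeta}-\beta$.

\emph{Step 2: the net points.}
If $a$ is the moved net point $(0,q)$, then $\norm{y}\leq\eta$. Hence $\norm{\alpha}=O(\eta/\delta)$, $\beta=1+O(\eta)$, and $\tilde z=q+O(\eta)$. The vector $\tilde q=\tilde z/\beta$ thus satisfies $\norm{\tilde q-q}\leq\delta^2$. Define
\[
\tilde P=\{\zeta\in V\mid\ip{\tilde q}{\zeta}\leq1\text{ for all net points}\}.
\]
Every unit vector of $V$ is within distance $\delta$ of some $q$, so every $\zeta\in\tilde P$ satisfies $(1-\frac32\delta^2)\norm{\zeta}\leq1$. Therefore $\tilde P$ is a polytope inside the ball of radius $2$, with the origin in its interior. If $\zeta\in\tilde P$ and $\ip{\tilde q}{\zeta}=1$, then $\ip{q}{\zeta/\norm{\zeta}}\geq1-\frac52\delta^2$, which implies that $\tilde q$ is within distance $3\delta$ of $\zeta/\norm{\zeta}$. So $\tilde q$ makes an angle at most $4\delta$ with $\zeta$. Consequently, any two non-zero vectors in the normal cone at a vertex of $\tilde P$ make an angle at most $8\delta$.

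\emph{Step 3: the other clusters.}
Let $a$ be the moved point $(w'+\delta f',-\tau b')$ of another cluster, and set $D=\norm{w-w'}\geq4\delta$. Using $\ip{f'}{w}=\ip{f'}{w-w'}\leq D$, we get
\[
\ip{y}{w}\leq1-\tfrac12D^2+\delta D+\eta\leq1-\delta D+\eta .
\]
Furthermore, $\norm{y^\perp}\leq2D$, so \eqref{eq:alpha} gives $\norm{\alpha}=O(D/\delta)$. It follows that
\[
\beta\geq(1-O(\kappa^2))\,\delta D,\qquad \norm{\tilde z}=O(\tau D/\delta)=O(\kappa\delta D).
\]
Hence $\ip{\tilde z}{\zeta}<\beta$ for all $\zeta\in\tilde P$.

Now let $\zeta$ be a vertex of $\tilde P$. Its vector $v$ satisfies $\ip{a}{v}\leq1$ for all points, with strict inequality for the other clusters. Equality holds for $a_1,\ldots,a_k$ and for $d-k$ net points whose vectors $\tilde z$ are linearly independent. So $v$ defines a facet $F(\zeta)$ with the origin on its inner side, and different vertices give different facets.

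\emph{Step 4: meeting $W$.}
Consider the vectors $\mu\in\R^k$ with $\sum\mu_i=1$ and all $\mu_i\geq\frac1{2k}$, and set $z(\mu)=-\sum\mu_iz_i$. The linear map $\mu\mapsto z(\mu)/\tau$ differs from the isometry $\mu\mapsto\sum\mu_ib_i$ by $O(\eta/\tau)=O(\kappa)$ in operator norm. The angle between $z(\mu)$ and $z(\mu')$ is therefore $\Omega(\norm{\mu-\mu'})$, and we can choose $\Omega(\delta^{-(k-1)})$ vectors $\mu$ for which these angles pairwise exceed $8\delta$. For each, let $\zeta$ be a vertex of $\tilde P$ that maximizes $\ip{z(\mu)}{\cdot}$. By Step~2, these vertices are distinct.

It remains to show that $F(\zeta)$ meets $W$. We index the net points on $F(\zeta)$ by $j$ and write $a^j,\alpha^j,\beta^j,\tilde z^j$ for their data. Optimality gives $z(\mu)=\sum_j\lambda_j\tilde z^j$ with $\lambda_j\geq0$. Taking the scalar product with $\zeta$, we find $\sum_j\lambda_j\beta^j=O(\tau)$, so $\sum_j\lambda_j=O(\tau)$. By \eqref{eq:eliminate},
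\begin{align}
\sum_j\lambda_ja^j+\sum_{i=1}^k\Big(\mu_i-\sum_j\lambda_j\alpha_i^j\Big)a_i
&=(0,z(\mu))+\sum_{i=1}^k\mu_ia_i=\Big(\sum_{i=1}^k\mu_iy_i,\,0\Big).
\end{align}
The coefficient of $a_i$ on the left is $\mu_i-O(\tau\eta/\delta)>0$. Dividing by the sum of the coefficients, we get a point of $F(\zeta)\cap W$. Adding over the clusters completes the proof.
\end{proof}

\heading{The lower bound.}
Given $\sigma$ and $n$, define $\delta$ by $\eta=4\sigma\sqrt{\log n+d+1}$. If $\sigma\sqrt{\log n}\leq c_d$ and $c_d$ is small enough, then $\delta\leq\kappa$. Since $\delta^2\geq\sigma/\kappa^2$, the configuration without repetitions has $O(\kappa\,\sigma^{-(d-k-1)/2})$ points, which is at most $n$ for small $\kappa$. We repeat net points until there are exactly $n$, and we use the configuration scaled by $\frac12$ as the means.

By \eqref{eq:tail}, all $\norm{g_i}$ are at most $\eta/2$ with probability at least $1-1/e$. In this event, the points $2a_i$ almost surely satisfy the assumptions of Lemma~\ref{lem:stable}. Scaling does not affect which facets meet $W$, so $\E[N]=\Omega(\delta^{-2(k-1)})$. Finally, $\delta^2$ is at most $\sigma\sqrt{\log n}$ times a constant that depends on $d$. This proves \eqref{eq:lower} and completes the proof of Theorem~\ref{thm:main}.

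\section{Discussion}
\label{sec:7}

We have determined the noise exponent for slices and shadows of perturbed polytopes by a fixed $k$-plane, provided $d\geq2k$. The upper bound rests on the anchored coordinates of Section~\ref{sec:4}, in which the anchor controls the clearance and the offset controls the depth. The construction shows that both can be as small as the noise at the same time. Some questions are not answered by our arguments:
\begin{itemize}
\item The constant in \eqref{eq:lower} depends on $d$, and the logarithmic factors in the two bounds differ. Can a $2$-dimensional shadow have order $d^{3/2}/\sigma$ vertices, with $d$ and $1/\sigma$ both large? Can the term $d^{3/2}\log n$ in \eqref{eq:shadow} be lowered to $d^{3/2}\sqrt{\log n}$?
\item The construction needs $k$ dimensions in addition to $W$. What is the noise exponent for $k<d<2k$? The first case is a plane in $\R^3$.
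\item We bound shadows and do not analyze a complete two-phase algorithm. As a function of $\sigma$ alone, the algorithm of \cite{BH25} is faster than any bound for fixed planes can guarantee. Can anchored coordinates combine its factor $\sigma^{-1/2}$ with the factor $d^{3/2}$?
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AZ99} N.~Amenta and G.~M. Ziegler. Deformed products and maximal shadows of polytopes. \emph{Contemp. Math.} 223 (1999), 57--90.
\bibitem{BH25} E.~Bach and S.~Huiberts. Optimal smoothed analysis of the simplex method. In \emph{Proc. 66th IEEE Sympos. Found. Comput. Sci.}, 2025.
\bibitem{Bor87} K.~H. Borgwardt. \emph{The Simplex Method: A Probabilistic Analysis.} Springer, 1987.
\bibitem{BI75} E.~M. Bronshteyn and L.~D. Ivanov. The approximation of convex sets by polyhedra. \emph{Siberian Math. J.} 16 (1975), 852--853.
\bibitem{DH20} D.~Dadush and S.~Huiberts. A friendly smoothed analysis of the simplex method. \emph{SIAM J. Comput.} 49 (2020), no.~5.
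\bibitem{DS05} A.~Deshpande and D.~A. Spielman. Improved smoothed analysis of the shadow vertex simplex method. In \emph{Proc. 46th IEEE Sympos. Found. Comput. Sci.}, 2005.
\bibitem{DGGT16} O.~Devillers, M.~Glisse, X.~Goaoc and R.~Thomasse. Smoothed complexity of convex hulls by witnesses and collectors. \emph{J. Comput. Geom.} 7 (2016), 101--144.
\bibitem{Dud74} R.~M. Dudley. Metric entropy of some classes of sets with differentiable boundaries. \emph{J. Approx. Theory} 10 (1974), 227--236.
\bibitem{EN17} H.~Edelsbrunner and A.~Nikitenko. Weighted Poisson--Delaunay mosaics. arXiv:1705.08735, 2017.
\bibitem{HLZ23} S.~Huiberts, Y.~T. Lee and X.~Zhang. Upper and lower bounds on the smoothed complexity of the simplex method. In \emph{Proc. 55th ACM Sympos. Theory Comput.}, 2023.
\bibitem{ST04} D.~A. Spielman and S.-H. Teng. Smoothed analysis of algorithms: why the simplex algorithm usually takes polynomial time. \emph{J. ACM} 51 (2004), 385--463.
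\bibitem{Ver09} R.~Vershynin. Beyond Hirsch conjecture: walks on random polytopes and smoothed complexity of the simplex method. \emph{SIAM J. Comput.} 39 (2009), 646--678.
\end{thebibliography}

\appendix
\section{On Gaussian Vectors}
\label{app:A}

We record the two standard estimates used above.

\heading{Tails.}
A standard Gaussian vector $G$ in $\R^m$ satisfies $\E[\exp(\norm{G}^2/4)]=2^{m/2}$. By Markov's inequality,
\begin{align}
\PP[\norm{G}>r]&\leq2^{m/2}e^{-r^2/4}\qquad\text{for all } r\geq0 .
\label{eq:tail}
\end{align}

\heading{Maxima.}
The projections of the vectors $g_i/\sigma$ to $W$ are standard Gaussian in $k$ dimensions. If $Z$ is the largest of their norms, then $R_0\leq1+\sigma Z$ in the notation of Section~\ref{sec:5}.

\begin{lemma}[Gaussian Maximum]
\label{lem:maximum}
$\E[Z^{k-1}]^{1/(k-1)}\leq2\sqrt{\log n}+4\sqrt k$.
\end{lemma}
\begin{proof}
By \eqref{eq:tail} and the union bound, $\PP[Z>2\sqrt{\log n+k+r}\,]\leq e^{-r}$ for all $r\geq0$. So $Z$ is stochastically dominated by $2\sqrt{\log n}+2\sqrt k+2\sqrt\xi$, in which $\xi$ is exponentially distributed with mean $1$. The $L^{k-1}$-norm of $\sqrt\xi$ is at most its $L^{2k}$-norm, which is $(k!)^{1/(2k)}\leq\sqrt k$. Minkowski's inequality gives the claim.
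\end{proof}

\end{document}
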